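# Soliton resolution for the KdV and mKdV equations in the quarter plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unified transform predicts that a solution of an integrable equation on the half-line breaks up into solitons and dispersing radiation. Existing derivations of this picture presuppose rapid decay of boundary values which are not part of the data. We prove it for the KdV and mKdV equations without that assumption, and without smallness, spatial weights, or genericity. For the KdV wavemaker problem with arbitrary $H^1$ data, the solution converges uniformly to a train of solitons. If the equation has no drift term, the boundary also absorbs the energy of the radiation. For the mKdV equation, solutions tend uniformly to zero in the defocusing case and resolve into outgoing breathers in the focusing case. The proofs develop the unified transform for boundary values which are only square integrable.

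AMS Subject Classification (2020): 35Q53, 37K15, 37K40, 35B40.

Keywords: Initial-boundary value problem, soliton resolution, nonlinear Fourier transform, global relation.

## 1. Introduction

On the line, the inverse scattering transform shows that a localized solution of an integrable equation eventually separates into solitons and radiation, see [13] for KdV and [7, 10] for mKdV. In the laboratory, solitons are produced by a wavemaker at one end of a channel. The corresponding model is an initial-boundary value (IBV) problem in the quarter plane $\{x\ge0,\ t\ge0\}$.

The unified transform of Fokas [16] extends inverse scattering to such problems. It predicts that the outgoing solitons correspond to the zeros of a spectral function $d(k)$, which is built from the initial data $u_0$ and the boundary values $g_j(t)=\partial_x^ju(0,t)$, $j=0,1,2$, see [5, 17, 18]. Lenells made the construction rigorous for mKdV in [20] and derived long-time asymptotics from it in [21]. These results require decay of all three boundary values, for instance $(1+t)g_j\in L^1$ in [20], although only one or two of them can be prescribed.

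The requirement fails even in the linear theory. If $u_t=u_{xxx}$ and $g_0=g_1=0$, then
$$\int_0^\infty e^{-st}g_2\,dt=\int_0^\infty e^{-s^{1/3}x}u_0\,dx,$$
so $(1+t)g_2\notin L^1$ unless $\int xu_0\,dx=0$.

Here we determine the long-time behavior, assuming nothing about the unknown boundary values, for the mKdV equation of [20],
$$u_t+6\lambda u^2u_x-u_{xxx}=0,\qquad\lambda=\pm1,\tag{1.1}$$
with $u_0,g_0,g_1$ prescribed, and for the KdV equation
$$u_t+\alpha u_x+6uu_x+u_{xxx}=0,\qquad\alpha\ge0,\tag{1.2}$$
with $u_0,g_0$ prescribed. The main results, Theorems 6.1 and 7.1, say the following.

1. For (1.2) with arbitrary compatible $u_0,g_0\in H^1(0,\infty)$, the zeros $i\kappa_j$ of $d$ are simple, and
$$\sup_{x\ge0}\Big|u(x,t)-\sum_{j\le J(t)}2\kappa_j^2\operatorname{sech}^2\big(\kappa_j(x-x_j(t))\big)\Big|\to0,\qquad x_j(t)=(\alpha+4\kappa_j^2)t+O(\sqrt t).$$
Here $J(t)$ increases to the number of zeros, which may be infinite.

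2. If $\alpha=0$, the $x$-derivative of the remainder tends to zero in $L^2$. If in addition $u_0$ is localized and the wavemaker stops after a finite time, then $u$ converges to a finite soliton train strongly in $H^1$, and we compute the number of solitons. This has no counterpart on the line, where the radiation keeps its energy.

3. For (1.1) with data of any size, $u\to0$ uniformly if $\lambda=1$. If $\lambda=-1$, then $u$ resolves into breathers of positive speed, whose eigenvalues are the zeros of $d$.

To our knowledge, these are the first large-data resolution theorems for these IBV problems. The closest unconditional results are the stability theorems of Cavalcante and Muñoz [6] for a single KdV soliton on the half-line, and the work of Antonopoulou and Kamvissis [1], who proved integrability of the Neumann value for defocusing NLS and for small focusing data. Their survey [2] describes the emergence of solitons in that problem as unproved.

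Three difficulties have to be overcome.

(a) The boundary destroys the conservation laws, and the spectrum of the Lax operator moves. We show that the transmission coefficient at time $t$ nevertheless converges. This defines $d$ and yields the global relation, which is a hypothesis in [20].

(b) Energy estimates place the unknown boundary values only in $L^2$. The jump matrix of the Riemann–Hilbert problem is then merely measurable, and steepest descent is unavailable. We instead take weak limits in the jump relation and find that every limit of translates of $u$ is reflectionless.

(c) Since $d$ depends implicitly on the data, the customary assumptions on its zeros cannot be checked. We must allow for multiple zeros and, in the focusing case, for singular inner factors.

Several ideas are borrowed. The KdV energy estimate goes back to Bona and Winther [4]. The principle that limits of translates are reflectionless is modeled on Remling's theorem [23]. The treatment of $L^2$ coefficients is a local form of Szegő theory [9, 11], and localization to a triangle appears in [19]. The identification of solitons follows Craig [8], and the monotonicity formulas are of the type used by Martel and Merle [22].

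Section 2 fixes the setting and proves the energy estimates. Sections 3 and 4 treat the two parts of the Lax pair, and Section 5 studies limits of translates. The main theorems are proved in Sections 6 and 7. The appendix contains three lemmas on linear systems and analytic functions.

## 2. Preliminaries

### 2.1. Solutions

All solutions are real. We write $H^s=H^s(0,\infty)$, and $\|\cdot\|$ is the $L^2$ norm in $x$. We work under one of two assumptions.

**(K)** $u$ is the solution of (1.2) with $u_0,g_0\in H^1$ and $u_0(0)=g_0(0)$.

This solution is provided by the global well-posedness theory of [3, 15]. We use that, for each $\tau>0$, it lies in $C([0,\tau];H^1)$, depends continuously in that space on $(u_0,g_0)\in H^1\times H^1$, and lies in $C([0,\tau];H^3)$ if $(u_0,g_0)\in H^3\times H^2$.

**(M)** $u\in C([0,\infty);H^3)$ solves (1.1) and $g_0,g_1\in H^1$. If $\lambda=-1$, then also $g_0,g_0',g_1\in L^1(0,\infty)$.

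In (M) the solution is taken as given. Nothing is assumed about $g_2$ or about the growth of $u$.

### 2.2. Lax pairs

Both equations are compatibility conditions for a pair
$$y_x=(i\theta_x\sigma_3+\mathsf U)y,\qquad y_t=(i\theta_t\sigma_3+\mathsf V)y,\tag{2.1}$$
where $\sigma_j$ are the Pauli matrices. For (1.1), let $h=u_{xx}-2\lambda u^3$, $\omega=4k^3$, $\theta=kx-\omega t$, and
$$\mathsf U=\begin{pmatrix}0&u\\ \lambda u&0\end{pmatrix},\qquad
\mathsf V=\begin{pmatrix}-2i\lambda ku^2&h-4k^2u+2iku_x\\ \lambda(h-4k^2u-2iku_x)&2i\lambda ku^2\end{pmatrix}.$$

For (1.2), let $\lambda=1$, $h=u_{xx}+3u^2+\alpha u$, and $\omega=\alpha k-4k^3$. The substitution $\psi=y_1+y_2$, $\psi_x=ik(y_1-y_2)$ turns the usual pair
$$\psi_{xx}=-(k^2+u)\psi,\qquad\psi_t=(4k^2-2u-\alpha)\psi_x+u_x\psi\tag{2.2}$$
into (2.1) with
$$\theta=kx-\omega t+\frac{Q}{2k},\qquad Q=\int_0^xu(x',t)\,dx'-\int_0^th(0,t')\,dt',$$
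$$\mathsf U=-\frac u{2k}\sigma_2,\qquad\mathsf V=\frac{iu^2}{2k}\sigma_3+u_x\sigma_1+\frac{u_{xx}-(4k^2-2u-\alpha)u}{2k}\sigma_2.$$

For real $k\ne0$, all propagators of (2.1) have the form
$$\begin{pmatrix}\bar A&B\\ \lambda\bar B&A\end{pmatrix},\qquad|A|^2-\lambda|B|^2=1.\tag{2.3}$$
In particular, they commute with the map $y\mapsto y^\sharp=(\lambda\bar y_2,\bar y_1)^T$.

### 2.3. Notation

We let $e_1,e_2$ be the standard basis of $\mathbb C^2$. The diagonal and off-diagonal parts of a matrix $R$ are $R^{(d)}$ and $R^{(o)}$. On the upper half-plane $\mathbb C_+$ we define
$$v(k)=\frac{\operatorname{Im}\omega(k)}{\operatorname{Im}k},\qquad\Omega_\pm=\{k\in\mathbb C_+:\pm v(k)>0\}.$$
Thus $v(k)$ is the speed of a soliton or breather with eigenvalue $k$. Both sets $\Omega_\pm$ are nonempty.

A *half-disk at* $s_0\in\mathbb R$ is a set $\{k\in\mathbb C_+:|k-s_0|<\rho\}$. Boundary values of analytic functions are nontangential. For Hardy and Smirnov classes and the inner-outer factorization we refer to [12].

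### 2.4. The unknown boundary values

**Lemma 2.1.** *Under (K) or (M), $\sup_t\|u(t)\|_{H^1}<\infty$ and $g_1,g_2\in L^2(0,\infty)$.*

*Proof.* Let $h_0=h(0,\cdot)$, $Z=1+\|h_0\|_{L^2(0,t)}$, and $M=1+\|u\|^2$. For $H^3$ solutions, the identities below are justified by mollifying in $t$.

For (1.2), we have $u_t=-h_x$, whence
$$\frac d{dt}\int u^2=2g_0h_0-g_1^2-2g_0^3-\alpha g_0^2,\qquad
\frac d{dt}\int(u_x^2-2u^3-\alpha u^2)=-h_0^2-2g_1g_0'.\tag{2.4}$$
The first identity gives $M+\|g_1\|^2_{L^2(0,t)}\le CZ$. The second, together with $\int|u|^3\le CM^{5/4}\|u_x\|^{1/2}$, gives $\|u_x\|^2+Z^2\le CZ^{5/3}$. This proves the lemma for $H^3$ solutions, with bounds that depend only on the $H^1$ norms of the data. General data are approximated by compatible data in $H^3\times H^2$. Along a subsequence, the boundary values of the approximations converge weakly in $L^2(0,\infty)$, and $g_1,g_2$ denote the limits.

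For (1.1), we have $u_t=h_x$. With $P=2uh-u_x^2+\lambda u^4$, direct computation gives
$$(u^2)_t=P_x,\qquad(u_x^2+\lambda u^4)_t=(2u_xu_t-h^2)_x,$$
$$(h^2-2\lambda u^2u_x^2-2u^6)_t=(2hu_{xt}-u_t^2-4\lambda u^2u_xu_t-\lambda P^2)_x.$$
The integral of the last density is $\int(u_{xx}^2+10\lambda u^2u_x^2+2u^6)+4\lambda g_0^3g_1$. Note also that $\|u_x\|^2\le C+M^{1/2}\|u_{xx}\|$.

If $\lambda=1$, the first and third laws give $M\le CZ$ and $\|u_{xx}\|+\|u^3\|\le CZ$. The second then gives $Z^2\le CZ^{3/2}$, as required.

If $\lambda=-1$, the term $P^2$ has a favorable sign. Hence
$$\|u_{xx}\|^2\le CZ+CM^{1/2}\|u_x\|^3,\qquad Z^2\le C+C\|u_x\|^2.$$
It follows that $Z^2+\|u_x\|^2\le CM^3$ and $\|u\|_\infty\le CM$. It remains to bound $M$. Let
$$m=\max_{[t_0,t_1]}M,\qquad F(t)=\int ue^{-x/(\delta m)}dx,\qquad0<\delta<1.$$
On $[t_0,t_1]$ we have $|F|\le\delta^{1/2}m$. Integrating by parts and using $\int|u|^3\le Cm^2$, we also find $|F'+h_0|\le C_\delta m$. Insert this in the first law and integrate $g_0F'$ by parts to get
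$$m\le M(t_0)+C+C\delta^{1/2}m+C_\delta m\|g_0\|_{L^1(t_0,\infty)}.$$
Choosing $\delta$ small and then $t_0$ large bounds $m$ independently of $t_1$. $\square$

For KdV, the lemma implies
$$|Q(x,t)|\le C(\sqrt x+\sqrt t),\qquad|Q(x,t)-Q(x',t)|\le C|x-x'|^{1/2}.\tag{2.5}$$

## 3. Spectral analysis of the $x$-part

Consider the $x$-part of (2.1) on the whole line with a real potential $\phi\in L^2(\mathbb R)$ in place of $u$. Here $\theta=kx$ for mKdV and $\theta=kx+\frac1{2k}\int_0^x\phi$ for KdV. For $x\ge x'$, let $E(x,x')$ be $e^{i\theta(x)-i\theta(x')}$ times the propagator from $x'$ to $x$.

**Theorem 3.1.** *There are unique vectors $\mu=\mu_\phi(x,k)$ and $\nu=\nu_\phi(x,k)$, analytic in $k\in\mathbb C_+$, such that $e^{i\theta}\mu$ and $e^{-i\theta}\nu$ solve the $x$-part, $\mu\to e_1$ as $x\to+\infty$, and $\nu\to e_2$ as $x\to-\infty$. They depend continuously on $\phi\in L^2$ and have the following properties.*

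*(a) A solution bounded at $+\infty$ is a multiple of $e^{i\theta}\mu$. A solution bounded at $-\infty$ is a multiple of $e^{-i\theta}\nu$.*

*(b) $|\mu|,|\nu|,\|E\|\le e^{C/\operatorname{Im}k}$, where $C$ depends only on $\|\phi\|$ and, for KdV, on a lower bound for $|k|$. For mKdV, $(\mu,\nu)\to I$ uniformly in $x$ as $\operatorname{Im}k\to\infty$.*

*(c) Boundary values exist a.e. on $\mathbb R$ and satisfy $|\mu_1|^2-\lambda|\mu_2|^2=|\nu_2|^2-\lambda|\nu_1|^2=1$.*

*(d) For defocusing mKdV, $|\mu_2|<|\mu_1|$ and $|\nu_1|<|\nu_2|$. For focusing mKdV, $|\mu|,|\nu|,\|E\|\le1$.*

*Proof.* Everything except (d) follows from Lemmas A.1 and A.3, applied to $y(x)$ and to $\sigma_1y(-x)$. For (d), if $y$ solves the mKdV $x$-part and $m=e^{-ikx}y$, then
$$\partial_x(|m_1|^2-\lambda|m_2|^2)=-4\lambda|m_2|^2\operatorname{Im}k.$$
This gives the assertions about $\mu$ and $E$, and $\nu$ is treated by reflection. $\square$

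The function $a_\phi(k)=\det(\mu_\phi,\nu_\phi)$ is independent of $x$. We call its zeros in $\mathbb C_+$ the *eigenvalues* of $\phi$. For KdV they are the points $i\kappa$ such that $-\kappa^2$ is an eigenvalue of the self-adjoint operator $-\partial_x^2-\phi$. For defocusing mKdV there are none, by (d).

We call $\phi$ *reflectionless* if $\nu_\phi$ is parallel to $\mu_\phi^\sharp$ for a.e. real $k$. This condition does not depend on $x$.

## 4. Spectral analysis of the $t$-part

Extend $u(\cdot,t)$ by zero to $x<0$. Let $\mu(x,t,k)$ and $\nu(x,t,k)$ be the associated vectors of Theorem 3.1, and let $X=e^{i\theta}\mu$. Then $\nu(0,t,k)=e_2$, so $a_{u(t)}(k)=\mu_1(0,t,k)$.

Define $\Phi(x,t,k)$ by solving the $t$-part along the boundary with $\Phi(0,0,k)=I$, and then the $x$-part at time $t$. It has determinant one and is analytic for $k\neq0$. For mKdV it is entire.

By Lemma 2.1, the appendix applies to the $t$-part at $x=0$ with $\gamma=-\omega$. In $\Omega_+$ we first conjugate by $\sigma_1$. We obtain a solution $T(x,t,k)=\Phi(x,t,k)T_0(k)$, analytic in $\Omega_+$, such that
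$$e^{i\theta(0,t,k)}T(0,t,k)\to e_2\quad\text{as }t\to\infty,\text{ locally uniformly in }\Omega_+.\tag{4.1}$$
Let $X_0(k)=X(0,0,k)$.

**Theorem 4.1.** *We have $X=\Phi X_0$, and there is an analytic function $d$ on $\mathbb C_+$ with the following properties.*

*(a) $\mu(0,t,k)\to d(k)e_1$ as $t\to\infty$, locally uniformly in $\mathbb C_+$.*

*(b) $d=\det(X_0,T_0)$ in $\Omega_+$.*

*(c) All zeros of $d$ lie in $\Omega_+$. For KdV they are purely imaginary, and for defocusing mKdV there are none.*

*(d) For focusing mKdV, $|d(k)|\ge e^{-C(|k|+|k|^2)}|X_0(k)|$ on the rays $\arg k=\pi/3,\,2\pi/3$.*

*Proof.* For an $H^3$ solution, $\Phi$ solves both equations in (2.1). Moreover $u,u_x,u_{xx}\to0$ as $x\to\infty$, locally uniformly in $t$. Propagating $X(x,0,k)$ in time at large $x$, we see that $e^{-i\theta}\Phi X_0\to e_1$ as $x\to\infty$. Hence $\Phi X_0=X$. This identity passes to the limit in the approximation of Lemma 2.1. Indeed, $\mu$ is continuous in the potential, and weak $L^2$ convergence of the coefficients of a linear system implies convergence of its propagator.

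Let $k\in\Omega_-$. By Theorem 3.1(b), $X(0,\cdot,k)$ is a nonzero bounded solution of the $t$-part. Lemma A.1 shows that $\mu(0,t,k)\to d(k)e_1$ with $d(k)\ne0$. The functions $\mu(0,t,\cdot)$ are locally bounded in $\mathbb C_+$, uniformly in $t$, so Vitali's theorem gives (a). Evaluating the constant $\det(X,T)$ at $x=0$ as $t\to\infty$ gives (b).

On the rays in (d), $k^3$ is real. The matrix of the $t$-part is then anti-Hermitian up to a term of size $O(|k|^2|g_0|+|k||g_1|+|k|g_0^2)$, which is integrable. Gronwall's inequality gives (d). These rays are the zero set of $v$, so (c) follows in the focusing case. In the other cases, (c) follows by applying Hurwitz's theorem to $a_{u(t)}\to d$, since $v(i\kappa)=\alpha+4\kappa^2>0$ for KdV. $\square$

**Remark 4.2.** In $\Omega_-$, the proof shows that $X$ is proportional to the eigenfunction normalized at $t=\infty$. This is the global relation. By (b), $d$ agrees with the function $d$ of [20] up to Schwarz reflection.

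Fix $y_0\in\mathbb C^2$ and let $p=\det(y_0,T_0)$ and $q=\det(X_0,y_0)$. Cramer's rule gives
$$pX+qT=d\,\Phi y_0,\qquad k\in\Omega_+.\tag{4.2}$$
Since $X_0$ and $T_0$ never vanish, $y_0$ can be chosen so that $pq\ne0$ at any given point.

## 5. Limit profiles

Let $x_n\ge0$ and $t_n\to\infty$. After passing to a subsequence, we may assume the following:

- $x_n$ has a limit in $[0,\infty]$, and $x_n/t_n\to\xi\in[0,\infty]$.
- $u(x_n+\cdot,t_n)\to\phi$ locally uniformly, where $\phi\in H^1(\mathbb R)$. Here we use Lemma 2.1 and $g_0(t)\to0$.
- $\mu(x_n+x,t_n,k)$ and $\nu(x_n+x,t_n,k)$ converge locally uniformly on $\mathbb R\times\mathbb C_+$.

We call $\phi$ a *profile of speed* $\xi$. By Theorem 3.1, the last two limits are $a_+\mu_\phi$ and $a_-\nu_\phi$ for some analytic functions $a_\pm(k)$. Taking determinants gives
$$d=a_+\,a_\phi\,a_-.\tag{5.1}$$

Let $\theta_n=\theta(x_n,t_n,k)$ and $\tau_n=x_n+t_n$. By (2.5),
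$$\theta_n/\tau_n\to\theta_\infty(k)=\frac{\xi k-\omega(k)}{1+\xi}$$
locally uniformly for $k\ne0$, where $\theta_\infty=k$ if $\xi=\infty$. Let $\mu_n=\mu(x_n,t_n,k)$ and $\nu_n=e^{i\theta_n}T(x_n,t_n,k)$. By (4.1) and the bound on $E$, we have $\nu_n-\nu(x_n,t_n,k)\to0$. Thus, in $\Omega_+$,
$$\mu_n\to a_+\mu_\phi(0),\qquad\nu_n\to a_-\nu_\phi(0),\qquad
pe^{2i\theta_n}\mu_n+q\nu_n=d\,e^{i\theta_n}\Phi(x_n,t_n)y_0.\tag{5.2}$$

**Theorem 5.1.** *Every profile $\phi$ is reflectionless, and its eigenvalues are zeros of $d$. Let $k_*$ be a zero of $d$.*

*(a) If $v(k_*)<\xi$, then $(a_+a_\phi)(k_*)\ne0$. If $v(k_*)>\xi$, then $(a_-a_\phi)(k_*)\neq0$.*

*(b) If $k_*$ is a simple zero and an eigenvalue of $\phi$, then $\operatorname{Im}\theta_n(k_*)$ is bounded.*

*(c) If $x_n$ maximizes $|X(\cdot,t_n,k_*)|$ on $[0,\infty)$, then $k_*$ is an eigenvalue of $\phi$.*

*Proof.* By (5.1), the eigenvalues of $\phi$ are zeros of $d$. We divide the rest into four claims.

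**Claim 1.** Assertions (a)–(c) hold.

*Proof of Claim 1.* Choose $y_0$ with $(pq)(k_*)\ne0$. If $v(k_*)<\xi$, then $e^{2i\theta_n}\to0$ uniformly near $k_*$. By (5.2), $a_-$ vanishes at $k_*$ to at least the order of $d$, and (5.1) gives the first half of (a). For the second half, multiply (5.2) by $e^{-2i\theta_n}$.

In (b), (5.1) gives $a_\pm(k_*)\ne0$. Hence $e^{2i\theta_n(k_*)}$ has a finite nonzero limit by (5.2).

In (c), a subsequence of $X(x_n+\cdot,t_n,k_*)/|X(x_n,t_n,k_*)|$ converges to a solution $y$ with potential $\phi$, and $|y|\le|y(0)|=1$ for $x>-\lim x_n$. If $x_n\to\infty$, Theorem 3.1(a) shows that $y$ is parallel to both $\mu_\phi$ and $\nu_\phi$. If $x_n\to x_\infty<\infty$, the same is true. Indeed, $\phi$ vanishes to the left of $-x_\infty$, and $y(-x_\infty)$ is parallel to $e_2$ by (4.1) and (4.2). $\triangledown$

Fix a real $s_0\ne0$ with $\omega'(s_0)\ne0$ and $\theta_\infty'(s_0)\neq0$. This excludes finitely many points. It suffices to prove that $\phi$ is reflectionless on a short interval $I$ centered at $s_0$. Let $\Delta$ and $w$ be the triangle and weight associated with $I$ in the appendix.

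For $L_n>x_n$, let $\hat\mu_n,\hat\nu_n$ be the vectors of Theorem 3.1 for the potential $u(\cdot,t_n)1_{[0,L_n]}$, evaluated at $x_n$. They are analytic across $I$. On $I$, (2.3) gives the jump relations
$$\hat\nu_n=a_n\hat\mu_n^\sharp+b_ne^{2i\theta_n}\hat\mu_n,\qquad
\lambda\hat\mu_n=a_n\hat\nu_n^\sharp-\bar b_ne^{-2i\theta_n}\hat\nu_n,\tag{5.3}$$
where $a_n=\det(\hat\mu_n,\hat\nu_n)$, $b_n=e^{-2i\theta_n}\det(\hat\nu_n,\hat\mu_n^\sharp)$, and $|a_n|^2-\lambda|b_n|^2=1$.

**Claim 2.** If $L_n$ grows fast enough, then $\hat\mu_n\to a_+\mu_\phi(0)$ and $\hat\nu_n\to a_-\nu_\phi(0)$ locally uniformly in $\mathbb C_+$, and $a_n,b_n$ converge in measure on $I$.

*Proof of Claim 2.* The first assertion follows from Lemma A.1. For the second, we transport both solutions to the corner of the quarter plane. Let
$$X^{(n)}=\Phi(x_n,t_n)^{-1}e^{i\theta_n}\hat\mu_n,\qquad Y^{(n)}=\Phi(x_n,t_n)^{-1}e^{-i\theta_n}\hat\nu_n.$$
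Then $a_n=\det(X^{(n)},Y^{(n)})$ and $b_n=\det(Y^{(n)},X^{(n)\sharp})$.

Lemma A.3(b) for the $x$-part at time $t_n$, together with $X=\Phi X_0$, allows us to choose $L_n$ so that $X^{(n)}\to X_0$ in measure. Moreover,
$$Y^{(n)}=\big(e^{-i\theta(0,t_n)\sigma_3}\Phi(0,t_n)\big)^{-1}e_2.$$
This converges in measure by Lemma A.3(a) for the $t$-part, conjugated by $\sigma_1$ if $\omega'(s_0)>0$. $\triangledown$

Let $o_n=1/a_n$ if $\lambda=1$, and $o_n=1$ if $\lambda=-1$.

**Claim 3.** The functions $o_n\hat\mu_n$ and $o_n\hat\nu_n$ satisfy (A.2), and $wo_n\hat\mu_n$, $wo_n\hat\nu_n$ are bounded in $L^2(I)$.

*Proof of Claim 3.* For $\lambda=-1$, use Theorem 3.1(d). Let $\lambda=1$. Neither $a_n$ nor its limit $d$ has zeros in a small half-disk at $s_0$. Hence (A.2) follows from Theorem 3.1(b) and Lemma A.2(a). It also holds for
$$G_n=(\hat\mu_{n,1}\hat\nu_{n,2}+\hat\mu_{n,2}\hat\nu_{n,1})/a_n,$$
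so $\int_IwG_n\,dk$ is bounded by Lemma A.2(b). On $I$, Theorem 3.1(c) gives
$$\operatorname{Re}G_n=\frac{|\hat\mu_{n,1}\hat\nu_{n,2}|^2-|\hat\mu_{n,2}\hat\nu_{n,1}|^2}{|a_n|^2}=\frac{|\hat\mu_n|^2+|\hat\nu_n|^2}{2|a_n|^2}.$$
Since $0\le w\le1$ on $I$, the claim follows. $\triangledown$

**Claim 4.** $\phi$ is reflectionless on $I$.

*Proof of Claim 4.* Suppose $\theta_\infty'(s_0)>0$. Since $\theta_n$ is real on the short interval $I$, we have $\operatorname{Im}\theta_n\ge c\tau_n\operatorname{Im}k$ in $\Delta$ for large $n$. By Claim 3 and Lemma A.2(c), $we^{2i\theta_n}o_n\hat\mu_n\to0$ weakly in $L^2(I)$.

Likewise, $wo_n\hat\mu_n$ and $wo_n\hat\nu_n$ converge weakly to the boundary values of their interior limits. These are scalar multiples of $\mu_\phi(0)$ and $\nu_\phi(0)$. They are nonzero a.e., being boundary values of nontrivial functions of class $E^2(\Delta)$.

Multiply the first relation in (5.3) by $w|o_n|^2$:
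$$\bar o_n\,(wo_n\hat\nu_n)=o_na_n\,(wo_n\hat\mu_n)^\sharp+\bar o_nb_n\,(we^{2i\theta_n}o_n\hat\mu_n).$$
The three coefficients are bounded by one and converge in measure. We may therefore take weak limits, and the last term disappears. One of the two remaining coefficients equals one, so $\nu_\phi(0)$ is parallel to $\mu_\phi(0)^\sharp$ a.e. on $I$. If $\theta_\infty'(s_0)<0$, use the second relation in (5.3) instead. $\square$

## 6. The KdV equation in the quarter plane

Let $S_\kappa(x)=2\kappa^2\operatorname{sech}^2\kappa x$. Let $\mathcal L_t$ be the operator $-\partial_x^2-u(\cdot,t)$ on $(0,\infty)$ with the Dirichlet condition at $x=0$.

**Theorem 6.1.** *Assume (K). The zeros of $d$ are simple and form a sequence $i\kappa_j$, $\kappa_1>\kappa_2>\cdots$, of length $N\in\{0,1,\dots,\infty\}$, with $\sum\kappa_j^3<\infty$. Put $\kappa_{N+1}=0$ if $N<\infty$, and let $v_j=\alpha+4\kappa_j^2$. There are functions $x_j(t)=v_jt+O(\sqrt t)$ such that, for every finite $J$ with $0\le J\le N$, the remainder*
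$$r_J(x,t)=u(x,t)-\sum_{j=1}^JS_{\kappa_j}(x-x_j(t))$$
*has the following properties as $t\to\infty$.*

*(a) $\sup_{x\ge0}|r_J(x,t)|\to2\kappa_{J+1}^2$.*

*(b) $\|r_J(t)\|_{L^2(x>ct)}\to0$ for every $c>v_{J+1}$.*

*(c) If $\alpha=0$, then $\limsup\|\partial_xr_J(t)\|\le C\kappa_{J+1}$, with $C$ independent of $J$.*

*(d) Suppose that $\alpha=0$, $(1+x)u_0\in L^1$, and $g_0(t)=0$ for $t\ge t_0$. Then $N$ is finite and equals the number of negative eigenvalues of $\mathcal L_{t_0}$, and $\|r_N(t)\|_{H^1}\to0$.*

*Proof.* We establish six claims.

**Claim 1.** A profile with no eigenvalue is zero. A profile with eigenvalue $i\kappa$ is a translate of $S_\kappa$.

*Proof of Claim 1.* Since $v(i\kappa)$ is injective in $\kappa$, Theorem 5.1(a) shows that a profile $\phi$ has at most one eigenvalue $i\kappa$. Let $G(x,z)$ be the diagonal of the resolvent kernel of $-\partial_x^2-\phi$. It is a Herglotz function of $z=k^2$, it satisfies $2\sqrt{-z}\,G\to1$ as $z\to-\infty$, and
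$$G_x^2-2GG_{xx}-4(z+\phi)G^2=1.\tag{6.1}$$

Let $\psi_+$ be the scalar solution corresponding to $e^{i\theta}\mu_\phi$. Since $\phi$ is reflectionless, $G(x,k^2+i0)=i|\psi_+|^2/(2k)$ for a.e. $k>0$. Thus $\arg G=\pi/2$ a.e. on $(0,\infty)$. On the negative axis, $G$ is positive below the spectrum and increasing on $(-\kappa^2,0)$. Hence it is negative exactly on an interval $(-\kappa^2,f(x)-\kappa^2)$. The exponential representation of Herglotz functions gives
$$G=\frac1{2\sqrt{-z}}\Big(1-\frac{f(x)}{z+\kappa^2}\Big),$$
with $f=0$ if there is no eigenvalue. Substituting in (6.1) and comparing powers of $z$, we find $\phi=2f$ and $\phi''=4\kappa^2\phi-3\phi^2$. The nonzero $H^1$ solutions of this equation are the translates of $S_\kappa$. $\triangledown$

**Claim 2.** The zeros of $d$ are simple.

*Proof of Claim 2.* Let $\psi=X_1+X_2$, which is real for imaginary $k$. Differentiating the first equation in (2.2) with respect to $k$, we obtain
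$$2k\int_0^\infty\psi^2dx=(\psi\,\psi_{xk}-\psi_x\psi_k)\big|_{x=0}.\tag{6.2}$$
Suppose that $k_*=i\kappa$ is a multiple zero. By (4.1) and (2.5), $T(0,t,k)=O(e^{-\delta t})$ near $k_*$ for some $\delta>0$. The right side of (4.2) vanishes to second order at $k_*$, so $X(0,t,k_*)$ and $X_k(0,t,k_*)$ are $O(e^{-\delta t})$.

By (6.2), $\|\psi\|=O(e^{-\delta t})$. Since $u$ is bounded, (2.2) then gives $\sup_{x\ge0}|X(x,t,k_*)|=O(e^{-\delta t})$. On the other hand, take $x_n=(v(k_*)+\epsilon)t_n$. By Theorem 5.1(a), $\mu_n(k_*)$ has a nonzero limit along a subsequence, so
$$|X(x_n,t_n,k_*)|\ge e^{-\kappa\epsilon t_n-C\sqrt{t_n}}.$$
This is a contradiction if $\kappa\epsilon<\delta$. $\triangledown$

**Claim 3.** The functions $x_j(t)$ exist and (a) holds. Moreover, $\sup_{x\ge ct}|r_J|\to0$ for $c>v_{J+1}$.

*Proof of Claim 3.* For a zero $i\kappa_j$, let $x_j(t)$ maximize $|X(\cdot,t,i\kappa_j)|$ on $[0,\infty)$. By Theorem 5.1(c) and Claim 1, every profile along $(x_j(t_n),t_n)$ has the form $S_{\kappa_j}(\cdot-x_0)$. In particular $x_j(t_n)\to\infty$, because a soliton does not vanish on a half-line. The bounded solution $y$ for this potential has $|y|^2$ proportional to $1-\tanh^4\kappa_j(x-x_0)$. Its maximum is at $0$, so $x_0=0$. Hence
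$$u(x_j(t)+\cdot,t)\to S_{\kappa_j}\quad\text{locally uniformly.}\tag{6.3}$$

It follows that the zeros are bounded, so they can be listed in decreasing order. By Theorem 5.1(b) and Claim 2,
$$\operatorname{Im}\theta(x_j(t),t,i\kappa_j)=\kappa_j(x_j(t)-v_jt)-\frac{Q(x_j(t),t)}{2\kappa_j}$$
is bounded as $t\to\infty$. With (2.5) this gives $x_j(t)=v_jt+O(\sqrt t)$. The solitons thus separate, and $\frac{16}3\sum\kappa_j^3\le\sup_t\|u\|^2$.

Now consider any sequence $(x_n,t_n)$ with profile $\phi$. If $\phi\neq0$, it has an eigenvalue $i\kappa_l$, and $\operatorname{Im}\theta_n(i\kappa_l)$ is bounded. The second estimate in (2.5) then shows that $x_n-x_l(t_n)$ is bounded. Together with (6.3), this shows that $r_J(x_n,t_n)\to0$ unless $x_n-x_l(t_n)$ is bounded for some $l>J$. In that case $\xi=v_l\le v_{J+1}$ and $\lim|r_J(x_n,t_n)|\le2\kappa_{J+1}^2$. If $J<N$, equality holds for $x_n=x_{J+1}(t_n)$. $\triangledown$

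**Claim 4.** Assertions (b) and (c) hold.

*Proof of Claim 4.* Let $\chi(x,t)$ be a smooth bounded weight with $\chi_x\geq 0$ and $\chi=\chi_{xx}=0$ at $x=0$. Then
$$\frac d{dt}\int\chi u^2=\int\big[(\chi_t+\alpha\chi_x+\chi_{xxx})u^2+\chi_x(4u^3-3u_x^2)\big]-2\chi_x(0,t)g_0g_1.\tag{6.4}$$
If $\chi$ vanishes near $x=0$, we also have
$$\frac d{dt}\int\chi(u_x^2-2u^3)\le\int\big[(\chi_t+\alpha\chi_x)(u_x^2-2u^3)+12\chi_xuu_x^2+\chi_{xxx}u_x^2\big],$$
where the term $-\int\chi_x[(u_{xx}+3u^2)^2+2u_{xx}^2]$ has been dropped. Both formulas extend to $H^1$ solutions by approximation.

Let $\mathcal E=u_x^2-2u^3+(1+2\sup|u|)u^2\ge u_x^2+u^2$. The two formulas give
$$\frac d{dt}\int\chi\mathcal E\le\int(\chi_t+C_0\chi_x)\mathcal E+C\|\chi_{xxx}\|_\infty.$$
Take $\chi=\chi_0((x-R)/t)$, where $\chi_0$ increases from $0$ to $1$ on $[C_0,C_0+1]$. The right side is then at most $Ct^{-3}$. Integrate from $t_1$ to $t$, and let $t$, $R$, and $t_1$ tend to infinity in this order. With $K=C_0+2$ we obtain $v_j<K$ and
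$$\|u(t)\|_{H^1(x>Kt)}\to0.\tag{6.5}$$

Next take $\chi=\beta(x/t)$ in (6.4). Write $r=r_J$ and
$$Y(t)=\int\beta(x/t)u^2dx-\sum_{j\le J}\beta(v_j)\|S_{\kappa_j}\|^2_{L^2(\mathbb R)}.$$
By (6.3) and the $H^1$ bound, all cross terms between $r$ and the solitons tend to zero. Also $\int_{\mathbb R}(4S_\kappa^3-3S_\kappa'^2-4\kappa^2S_\kappa^2)=0$. Hence $Y=\int\beta r^2+o(1)$ and
$$tY'=\int\beta'(x/t)\big[(\alpha-x/t)r^2+4r^3-3r_x^2\big]dx-2\beta'(0)g_0g_1+o(1).\tag{6.6}$$

For (b), fix $c_0\in(v_{J+1},c)$. Let $\beta(\xi)=e^{-1/(\xi-c_0)}$ for $\xi>c_0$, and $\beta=0$ otherwise. Then $(\xi-\alpha)\beta'\ge\delta\beta$ for $\xi\le K$ and some $\delta>0$. By Claim 3 and (6.5), $tY'\le-\delta Y+o(1)$. Thus $\limsup Y\le0$, which proves (b).

For (c), let $\beta(\xi)=\xi$ on $[0,K]$, with $0\le\beta'\le1$ and $\beta$ eventually constant. Since $Y$ is bounded and $g_0g_1\in L^1$, (6.5) and (6.6) imply
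$$3\liminf\|r_x\|^2\le4\limsup\int|r|^3\le C\kappa_{J+1}^2.$$
By (2.4), $\int(u_x^2-2u^3)$ converges as $t\to\infty$, and hence so does $\int(r_x^2-2r^3)$. We may therefore replace $\liminf$ by $\limsup$ after enlarging $C$. $\triangledown$

From now on we assume the hypotheses of (d).

**Claim 5.** $N<\infty$, and $\mathcal L_t$ has exactly $N$ negative eigenvalues for each $t\ge t_0$.

*Proof of Claim 5.* By Sturm's theorem, the number of eigenvalues of $\mathcal L_t$ below $-\kappa^2$ is the number of zeros of $\psi(\cdot,t,i\kappa)$ in $x>0$. Up to a bounded error, this is $1/\pi$ times the increment of the Prüfer angle of $(\psi,\psi_x)$ over $[0,\infty)$. The angle at infinity is independent of $t$. By (2.2), the angle at $x=0$ has time derivative $O(1+|g_1|+|g_2|)$, uniformly for $\kappa\le1$. By Bargmann's bound, $\mathcal L_0$ has at most $\int x|u_0|$ negative eigenvalues. Hence $\mathcal L_{t_0}$ has a finite number $n$ of them.

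For $t\ge t_0$, the function $e^{-\int_{t_0}^tg_1}\psi(0,t,k)$ is $C^1$ in $(t,k)$ by (2.2), and its zeros give the eigenvalues $z=k^2$. By (6.2) and the implicit function theorem, each negative eigenvalue satisfies
$$z'=4z\,\psi_x(0)^2/\|\psi\|^2,$$
so $Cz\le z'\le0$. The min-max values of $\mathcal L_t$ are continuous in $t$. Hence no eigenvalue emerges from zero, and the $n$ existing ones stay bounded away from zero.

Each soliton carries a compactly supported test function on which the form of $\mathcal L_t$ is negative, and the supports are disjoint for large $t$. Thus $N\le n$. Conversely, $r_N\to0$ uniformly, and $-\partial_x^2-S_\kappa$ has only one negative eigenvalue. A slowly varying partition of unity which separates the solitons therefore shows that the $(N+1)$-st min-max value of $\mathcal L_t$ tends to zero. Thus $n\le N$. $\triangledown$

**Claim 6.** $\|r_N(t)\|\to0$.

*Proof of Claim 6.* By (2.4) and (6.3), $\|r_N(t)\|^2$ has a limit $m$. By (a) and (b), this mass concentrates in the region where $x\to\infty$ and $x/t\to0$.

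Choose $c>0$ below all the speeds $v_1,\dots,v_N$. Let $\eta\in C_c^\infty([0,c))$ equal one near $0$. For large $\tau$, set
$$\chi(x)=\frac{x\,\eta(x/\tau)}{\sqrt{1+x}},\qquad\beta=\chi^2.$$
At time $\tau$, the support of $\chi$ is disjoint from those of the $N$ test functions above. By Claim 5, the form of $\mathcal L_\tau$ is nonnegative on $\chi$, that is,
$$\int\beta\,u(x,\tau)\,dx\le\int\chi'^2\,dx=O(\log\tau).\tag{6.7}$$

On the other hand, (1.2) gives
$$\frac d{dt}\int\beta u=3\int\beta'u^2+\int\beta'''u+2g_0.$$
Integrate over $[0,\tau]$. We have $|\beta'''|\le C(1+x)^{-4}+C\tau^{-2}1_{[0,c\tau]}$, and $u\to0$ on bounded sets of $x$. Hence the last two terms contribute $o(\tau)$. With $B(\xi)=\xi\eta(\xi)^2$, we also have
$$\beta'(x)=B'(x/\tau)+O\big((1+x)^{-2}+\tau^{-1}\big).$$
Each soliton contributes $o(\tau)$ to the first term, because $\int_0^\tau B'(v_jt/\tau)dt=0$. The remainder contributes $3m\tau+o(\tau)$, because $B'(0)=1$. Since $\int\beta u_0=O(1)$, (6.7) forces $m=0$. Together with (c), this proves (d). $\square$

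**Remark 6.2.** If $N=\infty$, a diagonal argument gives $J(t)\to\infty$ such that $r_{J(t)}\to0$ uniformly and, for $\alpha=0$, $\|\partial_xr_{J(t)}\|\to0$. We do not know whether the $L^2$ convergence in (d) holds for all data in (K) when $\alpha=0$.

## 7. The mKdV equation in the quarter plane

We first recall the multi-breathers of the focusing equation, see [14, Part I, Chapter II]. Take distinct $k_1,\dots,k_N\in\mathbb C_+\setminus i\mathbb R$ and nonzero constants $c_j$, with the set of pairs invariant under $(k,c)\mapsto(-\bar k,\bar c)$. There is a unique matrix $\Theta_N(x,k)$ which is rational in $k$, has no poles in $\overline{\mathbb C}_+$, is unitary on $\mathbb R$, equals $I$ at infinity, and satisfies
$$\det\Theta_N=\prod_{j=1}^N\frac{k-k_j}{k-\bar k_j},\qquad\Theta_N(x,k_j)\begin{pmatrix}c_je^{2ik_jx}\\-1\end{pmatrix}=0.$$
It has the form $(\mu_{\phi_N},\nu_{\phi_N})$ for a real Schwartz function $\phi_N$, the *multi-breather* with these data. For $N=2$ this is the usual breather.

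Breathers of equal speed do not separate, so we group them. Consider a finite or infinite sequence of such data, listed in symmetric pairs, with $\sum\operatorname{Im}k_j<\infty$ and
$$v(k_j)=12(\operatorname{Re}k_j)^2-4(\operatorname{Im}k_j)^2=\xi\quad\text{for all }j.$$
A *cluster of speed* $\xi$ with eigenvalues $\{k_j\}$ is the corresponding multi-breather if the sequence is finite, and the uniform limit of the $\phi_N$ if it is infinite.

**Theorem 7.1.** *Assume (M).*

*(a) If $\lambda=1$, then $\sup_{x\ge0}|u(x,t)|\to0$ as $t\to\infty$.*

*(b) Let $\lambda=-1$. Every sequence $t_n\to\infty$ has a subsequence with the following property. There are at most countably many clusters $\phi^{(j)}$, of speeds $\xi_j\in(0,\infty)$, and points $x_n^{(j)}$ with $x_n^{(j)}/t_n\to\xi_j$ and $|x_n^{(j)}-x_n^{(l)}|\to\infty$ for $j\ne l$, such that*
$$\lim_{J\to\infty}\limsup_{n\to\infty}\ \sup_{x\ge0}\Big|u(x,t_n)-\sum_{j\le J}\phi^{(j)}(x-x_n^{(j)})\Big|=0.\tag{7.1}$$
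*The eigenvalues of the clusters together form exactly the zero set of $d$, so they do not depend on the sequence. A simple zero belongs to exactly one cluster, and for this cluster $x_n^{(j)}=\xi_jt_n+O(1)$.*

*Proof.* Let $\lambda=1$ and let $\phi$ be a profile. For each $x$, the functions $\mu_{\phi,2}/\mu_{\phi,1}$ and $\nu_{\phi,1}/\nu_{\phi,2}$ are bounded and analytic in $\mathbb C_+$. By Theorem 5.1, their boundary values are complex conjugates. Hence they are constant, and the constant is zero by Theorem 3.1(b). The $x$-part now gives $\phi=0$. Thus every profile vanishes, which proves (a).

Let $\lambda=-1$, and let $\phi$ be a profile of speed $\xi$, with the notation of Section 5. By Theorem 3.1(d), all functions in (5.1) are bounded by one. The matrix $\Theta=(\mu_\phi,\nu_\phi)$ is bounded in $\mathbb C_+$. It is unitary a.e. on $\mathbb R$, because $\phi$ is reflectionless and $y^\sharp\perp y$. Hence $a_\phi=\det\Theta$ is an inner function. Since $a_\phi(i\kappa)\to1$ as $\kappa\to\infty$, it has no factor $e^{ick}$ with $c>0$. We shall show that it is a Blaschke product with simple zeros.

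Two observations will be used. First, every real $s_0\ne0$ has a half-disk $H\subset\Omega_+$ on which $e^{i\theta}T(0,t)$ is bounded uniformly in $t$, by Lemma A.3(c). Since $\|E\|\le1$, the functions $p,q,\mu_n,\nu_n$ are then bounded on $H$ uniformly in $n$.

The second is a *cancellation rule*. Let $\mathcal I$ be an ideal in the algebra of bounded analytic functions on a subdomain of $H$, closed under bounded pointwise limits. Let $F$ be one of the vectors $X_0,T_0,\mu_\phi(0),\nu_\phi(0)$. If $f$ is bounded and analytic and both entries of $fF$ lie in $\mathcal I$, then $f\in\mathcal I$. Indeed, $\mu_\phi(x)$ is an entire matrix times $\mu_\phi(0)$, and it tends boundedly to $e_1$ as $x\to\infty$. The other three vectors are treated in the same way. For $X_0$ the rule holds on any bounded domain in $\mathbb C_+$.

**Claim 1.** The singular measure of $a_\phi$ is supported in the finite set $\{0\}\cup\{\theta_\infty'=0\}$.

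*Proof of Claim 1.* Let $s_0\neq0$ and $\theta_\infty'(s_0)>0$. Shrink $H$ so that $e^{2i\theta_n}\to0$ boundedly on $H$. Let $I$ be a closed interval about $s_0$ inside the open diameter of $H$. Let $\Sigma$ be the singular inner function whose measure is the restriction to $I$ of the singular measure of $d$.

Then $|\Sigma|=1$ a.e. on $\mathbb R$, and $|\Sigma|$ is bounded below on $\mathbb C_+\setminus H$. By the maximum principle, $\|F/\Sigma\|_\infty\le C\|F\|_\infty$ for $F$ in the ideal $\mathcal I=\Sigma H^\infty(H)$. Thus $\mathcal I$ is closed under bounded pointwise limits.

Since $d\in\mathcal I$, (5.2) shows that the entries of $qa_-\nu_\phi(0)$ lie in $\mathcal I$ for every $y_0$. Two applications of the cancellation rule give $a_-\in\mathcal I$. Hence $a_-/\Sigma$ is bounded in $\mathbb C_+$, and (5.1) shows that $a_\phi$ has no singular mass on $I$. If $\theta_\infty'(s_0)<0$, the same argument applies to $pa_+\mu_\phi(0)$. $\triangledown$

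To treat multiple zeros and the remaining atoms, we differentiate (5.2). Let $\ell$ be a linear functional on $\mathbb C^2$ and put
$$F_n=p\,\ell(\mu_n),\qquad G_n=q\,\ell(\nu_n),\qquad R_n=e^{2i\theta_n}F_n+G_n.$$
By (5.2), $R_n$ is $d$ times an entire function. In any local coordinate,
$$F_nR_n'-(F_n'+2i\theta_n'F_n)R_n=F_nG_n'-F_n'G_n-2i\theta_n'F_nG_n.\tag{7.2}$$
After division by $-2i\tau_n$, the right side converges to
$$\theta_\infty'\,pq\,\ell(\mu_\phi(0))\,\ell(\nu_\phi(0))\;a_+a_-.\tag{7.3}$$

**Claim 2.** The zeros of $a_\phi$ are simple.

*Proof of Claim 2.* At a zero $k_*$ of $d$ of order $m$, the left side of (7.2) vanishes to order at least $m-1$. Hence so does (7.3). Since $\xi\ge0$, $\theta_\infty'$ has only real zeros. For suitable $y_0$ and $\ell$, all factors in (7.3) other than $a_+a_-$ are therefore nonzero at $k_*$. Now use (5.1). $\triangledown$

**Claim 3.** The singular measure of $a_\phi$ has no atoms.

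*Proof of Claim 3.* For real $s_0$, use the coordinate $\zeta=i/(k-s_0)$. The half-planes $\Pi_c=\{\operatorname{Re}\zeta>c\}$, $c>0$, correspond to disks tangent to $\mathbb R$ at $s_0$. For nonzero $F\in H^\infty(\Pi_c)$, let $\operatorname{ord}F$ be the largest $m\ge0$ such that $e^{m\zeta}F$ is bounded. By the canonical factorization, ord is additive under multiplication and is unchanged when $c$ is increased. We must show that $\operatorname{ord}a_\phi=0$.

The ideals $e^{-m\zeta}H^\infty(\Pi_c)$ are closed under bounded pointwise limits. The cancellation rule with $f=1$ therefore shows that each vector to which it applies has an entry of order zero.

Let $s_0\ne0$, take $c$ so large that $\Pi_c\subset H$, and let $m=\operatorname{ord}d$. By Cauchy's estimates, the left side of (7.2) lies in $e^{-m\zeta}H^\infty(\Pi_{c+1})$ for each $n$, and the convergence to (7.3) is bounded on $\Pi_{c+1}$. Thus (7.3) has order at least $m$. The rational function $\theta_\infty'$ has order zero. So do $p$, $q$, $\ell(\mu_\phi(0))$, and $\ell(\nu_\phi(0))$, provided $y_0$ and $\ell$ each avoid two proper subspaces. Hence $\operatorname{ord}(a_+a_-)\ge m$, and $\operatorname{ord}a_\phi=0$ by (5.1).

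Let $s_0=0$ and suppose $m=\operatorname{ord}d>0$. By Theorem 4.1(d), $e^{m\zeta}X_0$ is bounded on the ray $\arg\zeta=\pi/6$. It is also bounded at the imaginary $\zeta$-axis and has exponential type. By the Phragmén–Lindelöf principle, it is bounded for $\operatorname{Re}\zeta>0$. This is impossible, since $X_0$ has an entry of order zero. Hence $\operatorname{ord}a_\phi\le\operatorname{ord}d=0$. $\triangledown$

**Claim 4.** Either $\phi=0$, or $0<\xi<\infty$ and $\phi$ is a cluster of speed $\xi$ whose eigenvalues are the zeros of $a_\phi$.

*Proof of Claim 4.* By Claims 1–3, $a_\phi$ is a Blaschke product with simple zeros $k_j$. By Theorems 4.1(c) and 5.1(a), $\xi=v(k_j)>0$ for each $j$, so no $k_j$ is imaginary. Their imaginary parts are bounded by Theorem 3.1(b). Hence the $k_j$ are bounded, and the Blaschke condition reads $\sum\operatorname{Im}k_j<\infty$.

Define $c_j$ by $\nu_\phi(x,k_j)=c_je^{2ik_jx}\mu_\phi(x,k_j)$. These data are symmetric because $\phi$ is real. List them in pairs and let $N\ge0$ be even, with $\Theta_0=I$ and $\phi_0=0$.

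Fix $x$. The matrix $D=\Theta\Theta_N^{-1}$ has removable singularities at $k_1,\dots,k_N$. It is bounded in $\mathbb C_+$ and unitary a.e. on $\mathbb R$, so $D^*D\le I$. At $k=i\kappa$ it follows that
$$\|I-D^*D\|\le1-|\det D|^2\le\frac4\kappa\sum_{j>N}\operatorname{Im}k_j.$$
The integral equations for $\mu_\phi$ and $\nu_\phi$ show that $\Theta(x,i\kappa)=I+O(1/\kappa)$, and that both off-diagonal entries equal $\phi(x)/(2\kappa)+o(1/\kappa)$. The same holds for $\Theta_N$ and $\phi_N$. The off-diagonal entries of the nonnegative matrix $I-D^*D$ are therefore $(\phi_N-\phi)/\kappa+o(1/\kappa)$. They are bounded by half its norm, so
$$|\phi(x)-\phi_N(x)|\le2\sum_{j>N}\operatorname{Im}k_j.$$
This proves the claim. $\triangledown$

**Claim 5.** Assertion (b) holds.

*Proof of Claim 5.* Choose $x_n^{(1)}$ where $|u(\cdot,t_n)|$ is maximal, and pass to a subsequence with profile $\phi^{(1)}$. Subtract its translate and repeat with the remainder, stopping if the remainder tends to zero uniformly along a subsequence. Finally, take a diagonal subsequence.

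Each remainder tends to zero near the points already chosen, so the new points diverge from them. Hence the $\phi^{(j)}$ are profiles of $u$, and $\sum\|\phi^{(j)}\|_{H^1(\mathbb R)}^2\le\sup_t\|u\|_{H^1}^2$. If the process does not stop, then $\phi^{(j)}(0)\to0$. This proves (7.1), and the $\phi^{(j)}$ are clusters by Claim 4.

By (7.1), every nonzero profile along these times is a translate of some $\phi^{(j)}$. Theorem 5.1(c) therefore shows that every zero of $d$ occurs. If a simple zero $k_*$ belongs to $\phi^{(j)}$, then $x_n^{(j)}-v(k_*)t_n$ is bounded by Theorem 5.1(b). This can hold for only one $j$. $\square$

**Remark 7.2.** If the zeros of $d$ are simple and distinct pairs $\{k,-\bar k\}$ have distinct speeds, then there is exactly one cluster for each pair, and it is a single breather. In every case, no soliton survives and nothing remains trapped at the boundary.

**Remark 7.3.** The proofs never solve a Riemann–Hilbert problem, so they do not need the vanishing lemma assumed in [20] for $\lambda=1$. On the other hand, they give no decay rate and no pointwise formula for the radiation. Such formulas are derived in [21] under assumptions on all three boundary values.

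## Appendix A. Linear systems with $L^2$ coefficients

Consider the system
$$y'=(i\vartheta'(s)\sigma_3+R(s))y,\qquad s\ge0,\qquad\operatorname{tr}R=0,\tag{A.1}$$
with propagator $\Psi(s,r)$. For $s\ge r$, let
$$E(s,r)=e^{i\vartheta(s)-i\vartheta(r)}\Psi(s,r),\qquad\mu^s(r)=(E_{22},-E_{21})^T.$$
Then $e^{i\vartheta}\mu^s$ is the solution which equals $e^{i\vartheta(s)}e_1$ at $s$.

**Lemma A.1.** *Suppose that $\gamma\in\mathbb C_+$ and*
$$b:=\frac{|\vartheta'-\gamma|^2+|R^{(o)}|^2}{\operatorname{Im}\gamma}+|R^{(d)}|\in L^1(0,\infty).$$
*Then, with an absolute constant $C$ and $\epsilon(r)=\exp(C\int_r^\infty b)-1$,*
$$\|E(s,r)\|^2\le1+\epsilon(r),\qquad|\mu^s(r)-e_1|^2\le\epsilon(r).$$
*The limit $\mu(r)=\lim_{s\to\infty}\mu^s(r)$ exists, and every bounded solution of (A.1) is a multiple of $e^{i\vartheta}\mu$.*

*Proof.* The function $m=e^{-i\vartheta}y$ solves $m'=(\operatorname{diag}(0,-2i\vartheta')+R)m$. For $z=m-\delta e_1$ with $\delta\in\{0,1\}$, we get
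$$-\tfrac12(|z|^2)'\le-2|z_2|^2\operatorname{Im}\gamma+C\big(|\vartheta'-\gamma|+|R^{(o)}|\big)|z_2|(|z|+\delta)+C|R^{(d)}|(|z|^2+\delta).$$
The right side is at most $Cb(|z|^2+\delta)$. The map $m(s)\mapsto m(r)$ is the adjugate of $E(s,r)$, which has the same norm as $E(s,r)$. Gronwall's inequality gives both estimates.

The limit exists because $\mu^{s'}(r)-\mu^s(r)=\operatorname{adj}E(s,r)\,(\mu^{s'}(s)-e_1)$. Finally, $\operatorname{Im}\vartheta(s)\to\infty$, so the Wronskian of $e^{i\vartheta}\mu$ with a bounded solution is zero. $\square$

In our applications the convergence is locally uniform in $k$ and uniform on $L^2$-compact sets of potentials. This gives the analyticity and continuity used above.

Let $H$ be a half-disk of radius $\rho\le1$ at $s_0$. Let $I=[s_1,s_2]$ be centered at $s_0$, of length at most $\rho/2$. Let $\Delta\subset H$ be the triangle with base $I$ and base angles $\pi/8$, and set
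$$w(k)=\exp\big(-(k-s_1)^{-3}-(s_2-k)^{-3}\big).$$
Then $|w|\le1$ on $\Delta$, $w>0$ inside $I$, and $|w|\le\exp(-c(\operatorname{Im}k)^{-3})$ on the two slanted sides. We consider sequences $F_n$ which are analytic near $\bar\Delta$ and satisfy
$$|F_n(k)|\le\exp\big(C(\operatorname{Im}k)^{-2}\big),\qquad k\in\bar\Delta\setminus I.\tag{A.2}$$

**Lemma A.2.** *(a) Suppose that $A_n$ is analytic and zero-free in $H$, that $|A_n|\le e^{C/\operatorname{Im}k}$ there, and that $|A_n|\ge c>0$ on $I+i\rho/4$. Then $1/A_n$ obeys the bound (A.2).*

*Now let $F_n$ satisfy (A.2) and converge pointwise to $F$ on $\bar\Delta\setminus I$.*

*(b) The integrals $\int_IwF_n\,dk$ are bounded. They tend to zero if $F=0$.*

*(c) If $wF_n$ is bounded in $L^2(I)$, then $wF\in E^2(\Delta)$, and $wF_n$ converges weakly in $L^2(I)$ to the boundary value of $wF$.*

*(d) If $|F_n|\le1$ on $I$, then $|wF_n|\le C'$ in $\Delta$, where $C'$ depends only on $I$ and the constant in (A.2).*

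*Proof.* For (a), let $k=s+iy\in\bar\Delta\setminus I$. The function $2C/y-\log|A_n|$ is nonnegative and harmonic in the disk with center $s+i\rho/4$ and radius $\rho/4-y/2$. By Harnack's inequality, its value at $k$ is $O(y^{-2})$.

On the slanted sides, $wF_n$ is uniformly bounded. Cauchy's theorem and dominated convergence give (b), and the maximum principle gives (d). In (c), $wF_n$ is bounded in the Hilbert space $E^2(\Delta)$, and Cauchy's formula identifies every weak limit with $wF$. $\square$

**Lemma A.3.** *Let $\vartheta,R,\gamma$ depend analytically on $k$ in a disk centered at $s_0\in\mathbb R$, with $\partial_k\gamma(s_0)>0$. Suppose that $|\vartheta'-\gamma|+|R^{(o)}|$ has a majorant in $L^2(0,\infty)$ and $|R^{(d)}|$ has a majorant in $L^1(0,\infty)$, both independent of $k$. For real $k$, suppose that $\gamma$ and $\vartheta$ are real and $\Psi$ has the form (2.3). Then there is an interval $I$ about $s_0$ with the following properties.*

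*(a) $W(s)=e^{-i\vartheta(s)\sigma_3}\Psi(s,0)$ converges in measure on $I$ as $s\to\infty$.*

*(b) $\mu(r)$ has boundary values a.e. on $I$, and $\mu^s(r)$ converges to them in measure.*

*(c) If $\lambda=-1$, then $\mu(r)$ is bounded on a half-disk at $s_0$, uniformly in $r$.*

*Proof.* On a small half-disk $H$ we have $\operatorname{Im}\gamma\ge c\operatorname{Im}k$. Let $A=E_{22}(s,r)$ with $s\ge r+1$. By Lemma A.1, $\|E\|\le e^{C/\operatorname{Im}k}$ in $H$. Moreover, $A\to1$ as $r\to\infty$, locally uniformly in $H$ and uniformly in $s$.

Suppose $\lambda=1$. We show that $A$ has no zeros near $s_0$ when $r$ is large. For $l\in[1,2]$, the matrix $\Psi=\Psi(r+l,r)$ converges to $e^{i\gamma l\sigma_3}$ as $r\to\infty$, together with its $k$-derivative, uniformly near $s_0$. The Hermitian matrix $\sigma_3-\Psi^*\sigma_3\Psi$ vanishes for real $k$. Near $s_0$, its derivative with respect to $\operatorname{Im}k$ is close to $2l\,\partial_k\gamma(s_0)$ times the identity.

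After shrinking $H$, we thus have $\Psi^*\sigma_3\Psi\le\sigma_3$ in $H$ for all large $r$. This inequality is preserved under products, so it holds for $\Psi(s,r)$ whenever $s\ge r+1$. Testing it on $e_2$ gives $|\Psi_{22}|\ge1$, and hence $A\ne0$.

For either sign of $\lambda$, let $F=A^{-\lambda}$. Then $|F|\le1$ on $I$ by (2.3), and $F$ satisfies (A.2) for large $r$, by Lemma A.2(a) when $\lambda=1$. Lemma A.2(b) gives
$$\int_Iw|1-F|^2dk\le2\operatorname{Re}\int_Iw(1-F)\,dk\to0\qquad\text{as }r\to\infty,$$
uniformly in $s\geq r+1$. The matrix $W(s)W(r)^{-1}$ has the form (2.3) with this same $A$, so it tends to the identity in measure. It follows first that $W(s)$ is bounded in measure, and then that it is Cauchy in measure. This proves (a).

By (a), $\mu^s(r)=e^{-i\vartheta(r)}\Psi(r,0)W(s)^{-1}e_1$ converges in measure. It suffices to identify the limit for one large $r$. Apply Lemma A.2(c) to $\mu^s(r)$ if $\lambda=-1$, and to $1/A$ and $E_{21}/A$ if $\lambda=1$. These functions are bounded by one on $I$, so their weak limits agree with their limits in measure. The limit of $1/A$ is nonzero a.e. by (a). This proves (b).

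Finally, if $\lambda=-1$, then $|\mu^s(r)|=1$ on $I$, and (c) follows from Lemma A.2(d). $\square$
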